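\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}_2(\RR)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
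\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Anderson transition for L\'evy--Khintchine Laplacians]{The Anderson Transition for L\'evy--Khintchine Random Laplacian Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectral type of the local limit of random Laplacian matrices $L_n=A_n-D_n$ whose row sums converge to a purely non-Gaussian infinitely divisible law. Under a regularity assumption on the L\'evy measure $m$, we prove that a localized phase exists if and only if $\int_{|x|\le1}|x|\log(1/|x|)\,dm(x)$ is finite. When the integral diverges, the whole spectrum is purely absolutely continuous. When it converges, the spectrum is pure point at high energy, and the absolutely continuous phase is exactly the set where a compact transfer operator has spectral radius greater than one. If the small jumps have both signs, this phase contains an interval around zero.

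In particular, the Laplacian of a L\'evy matrix of index $\alpha$ is delocalized at all energies for $1\le\alpha<2$. For two-sided tails it has an Anderson transition for every $0<\alpha<1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns localization and delocalization for the random matrices
\begin{equation}\label{eq:Ln}
L_n=A_n-D_n,
\end{equation}
where $A_n$ is an $n\times n$ real symmetric matrix with zero diagonal and i.i.d.\ entries above the diagonal, and $D_n$ is the diagonal matrix of the row sums of $A_n$. Equivalently, $-L_n=\sum_{i<j}A_{ij}(e_i-e_j)(e_i-e_j)^{\mathsf T}$ is the Laplacian of a network with conductances $A_{ij}$, which may have either sign.

For entries of finite variance, the limiting eigenvalue distribution was found by Bryc, Dembo and Jiang \cite{BDJ}, and the extreme eigenvalues are studied in \cite{CLO}. Huang and Landon \cite{HL} proved bulk delocalization and universality for Erd\H{o}s--R\'enyi graphs of polynomially growing degree. For heavy-tailed entries, the basic result is due to Campbell and O'Rourke. The terminology is recalled in Subsection \ref{sec:LK}.

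\begin{theorem}[\cite{CO}]\label{thm:CO}
Let $\{A_n\}$ be a L\'evy--Khintchine ensemble with characteristics $(0,b,m)$ which satisfies Condition \textbf{C1} of \cite{CO}; in particular $\int\min(1,|x|)\,dm<\infty$. Then the empirical spectral measure of $L_n$ converges to the expected spectral measure, at the root, of a random operator $L$ on the Poisson weighted infinite tree. The resolvent of $L$ at the root is the unique solution of a recursive distributional equation.
\end{theorem}

The limiting measure does not reveal whether the states are extended or localized. That is decided by the spectral type of $L$, about which, to our knowledge, nothing has been proved. For sparse Laplacians the question has been examined by non-rigorous and numerical methods \cite{BM,MNB}. On Galton--Watson trees, absolutely continuous spectrum was obtained in \cite{AB} when the degrees are concentrated, and it was excluded in \cite{BO} for the adjacency operator of barely supercritical percolation clusters. Neither regime includes heavy tails.

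We find the exact condition on $m$ under which $L$ has a localized phase. It is not the summability condition in Theorem \ref{thm:CO}, but is stronger than it by one logarithm.

\subsection{L\'evy matrices}
In a L\'evy matrix, the entries lie in the domain of attraction of an $\alpha$-stable law, $0<\alpha<2$, and the right tail carries a proportion $\theta\in[0,1]$ of the total tail. After scaling, and centering if $\alpha\ge1$, the row sums converge to a stable law with L\'evy measure
\begin{equation}\label{eq:stable}
dm_{\alpha,\theta}(x)=\alpha|x|^{-1-\alpha}\big(\theta\one_{\{x>0\}}+(1-\theta)\one_{\{x<0\}}\big)\,dx .
\end{equation}

For the matrix $A_n$ itself, a localization transition was predicted in \cite{CB,TBT}. The first rigorous results are due to Bordenave and Guionnet \cite{BG1,BG2}, and complete delocalization for $1<\alpha<2$ is proved in \cite{ALY}. For $\alpha<1$, Aggarwal, Bordenave and Lopatto \cite{ABL} proved delocalization wherever an explicit function exceeds one, and localization on the unbounded components of the set where it is below one. They showed that there is a single positive mobility edge when $\alpha$ is near $0$ or $1$.

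These works use the fact that the self-energy of $A_n$ is a stable random variable. This is lost for $L_n$, whose diagonal is as large as the largest entries of each row and is built from those same entries.

\subsection{L\'evy--Khintchine matrices}\label{sec:LK}
The following class was introduced by Jung \cite{Jung}.

\begin{definition}
The matrices $\{A_n\}$ in \eqref{eq:Ln} form a \emph{L\'evy--Khintchine ensemble with characteristics $(0,b,m)$} if their row sums converge in distribution to the law with characteristic function
\begin{equation}\label{eq:LK}
u\mapsto\exp\Big(iub+\int\Big(e^{iux}-1-\frac{iux}{1+x^2}\Big)dm(x)\Big).
\end{equation}
Here $m$ is a measure on $\RR\setminus\{0\}$ with $\int\min(1,x^2)\,dm<\infty$. We say that $m$ has \emph{finite variation} if $\int\min(1,|x|)\,dm<\infty$.
\end{definition}

We do not assume finite variation, so all $\alpha\in(0,2)$ are allowed.

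\subsection{Notation}
The set $\NN^f$ of finite words over $\NN$ is viewed as a tree with root $\varnothing$, in which the children of $v$ are $v1,v2,\dots$, and $|v|$ is the length of $v$. We write $|B|$ for the Lebesgue measure of $B\subset\RR$, and $\langle f_1,f_2\rangle=\int_\RR f_1f_2$ for nonnegative functions. An operator is \emph{purely absolutely continuous} (respectively \emph{pure point}) \emph{on $B$} if its singular (respectively continuous) spectral measures vanish on $B$. The letters $C$ and $\kappa$ denote positive constants which may change from line to line. Unless stated otherwise they depend only on $m$.

\section{Main results}

Fix $b$ and a L\'evy measure $m$ of infinite total mass. Attach to each $v\in\NN^f$ an independent Poisson process $(c_{vj})_{j\ge1}$ of intensity $m$, ranked by decreasing modulus. We call $c_{vj}$ the \emph{conductance} of the edge $\{v,vj\}$, and we write $\cT$ for the weighted tree. Put $c_\varnothing=0$ and
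\[
d_v=b+\lim_{\delta\downarrow0}\Big(\sum_{j:|c_{vj}|>\delta}c_{vj}-\int_{|x|>\delta}\frac{x}{1+x^2}\,dm(x)\Big).
\]
The limit exists almost surely and has law \eqref{eq:LK}. Define $H$ on finitely supported vectors by
\[
\langle\delta_v,H\delta_v\rangle=d_v+c_v,\qquad \langle\delta_v,H\delta_{vj}\rangle=\langle\delta_{vj},H\delta_v\rangle=-c_{vj},
\]
with all other entries zero. This operator is essentially self-adjoint (Lemma \ref{lem:sa}), and it is the local limit of $-L_n$ (Lemma \ref{lem:local}).

Changing $b$ only translates the spectrum. When $m$ has finite variation we therefore always choose $b$ so that $d_v=\sum_jc_{vj}$. Then $-H$ is the operator $L$ of Theorem \ref{thm:CO}.

Let $\Sigma$ be the support of the law \eqref{eq:LK}. By \cite[Theorem 24.10]{Sato}, $\Sigma=\RR$ unless $m$ has finite variation and is carried by one half-line. In that case $\Sigma$ is the closure of this half-line. It then contains the spectrum of $H$, because the quadratic form of $H$ has a sign.

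Let $\mu_\varnothing$ be the spectral measure of $H$ at $\delta_\varnothing$, and set
\[
h(z)=\langle\delta_\varnothing,(H-z)^{-1}\delta_\varnothing\rangle^{-1},\qquad h(E)=\lim_{\eta\downarrow0}h(E+i\eta).
\]
We call $h$ the \emph{field} of $\cT$. The \emph{delocalized phase} is the deterministic set
\[
\cA=\{E\in\RR:\ \Im h(E)<0\text{ almost surely}\}.
\]
By Lemma \ref{lem:boundary}, almost surely the absolutely continuous part of $\mu_\varnothing$ has a positive density on $\cA$ and vanishes off $\cA$. All statements about $\cA$ are understood up to Lebesgue null sets.

\begin{definition}
The measure $m$ satisfies Condition \textbf{C2} if:
\begin{itemize}
\item $m$ is absolutely continuous;
\item there are $\beta\in(0,2)$ and $\kappa>0$ such that
\begin{equation}\label{eq:Orey}
\int_{|x|\le s}x^2\,dm(x)\ge\kappa s^{2-\beta}\qquad\text{for }0<s\le1 .
\end{equation}
\end{itemize}
\end{definition}

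The bound \eqref{eq:Orey} is Orey's condition for \eqref{eq:LK} to have a smooth density. Nothing is assumed about the tails of $m$. The quantity which decides the phase diagram is
\[
I(m)=\int_{|x|\le1}|x|\log\frac1{|x|}\,dm(x).
\]

\begin{remark}\label{rem:examples}
The following measures satisfy Condition \textbf{C2}.
\begin{enumerate}
\item[(i)] The stable measures \eqref{eq:stable}, with $\beta=\alpha$. Here $I(m)<\infty$ if and only if $\alpha<1$.
\item[(ii)] The measures $x^{-2}\log^{-p}(1/|x|)\one_{\{|x|<1/2\}}\,dx$. They have finite variation for $p>1$, but $I(m)<\infty$ only for $p>2$.
\end{enumerate}
\end{remark}

\begin{theorem}[Threshold for the existence of a localized phase]\label{thm:threshold}
Let $m$ satisfy Condition \textbf{C2}.
\begin{enumerate}
\item[(i)] If $I(m)=\infty$, then $\cA=\Sigma$. Almost surely the spectrum of $H$ equals $\Sigma$ and is purely absolutely continuous.
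\item[(ii)] If $I(m)<\infty$, then there is $E_+<\infty$ such that almost surely the spectrum of $H$ outside $[-E_+,E_+]$ is nonempty and pure point.
\end{enumerate}
\end{theorem}

In the second case we can say which energies are delocalized. For almost every $E$, the variable $\Re h(E)$ has a bounded density $\rho_E$ (Lemma \ref{lem:density}). On the space $X=L^2(\RR)\cap L^\infty(\RR)$, consider the operator
\begin{equation}\label{eq:T}
T_EF(\xi)=\iint\Big|\frac{c}{c+\xi+v}\Big|\,F\Big(\frac{c(\xi+v)}{c+\xi+v}\Big)\rho_E(v)\,dv\,dm(c).
\end{equation}

\begin{theorem}[Equation for the mobility edge]\label{thm:edge}
Let $m$ satisfy Condition \textbf{C2} and $I(m)<\infty$. For almost every $E$ the operator $T_E$ is compact, and its spectral radius $r(E)$ has the following properties.
\begin{enumerate}
\item[(i)] $\cA=\{E\in\Sigma:r(E)>1\}$, and almost surely $H$ is purely absolutely continuous on this set.
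\item[(ii)] Almost surely $H$ is pure point on $\{E:r(E)<1\}$.
\item[(iii)] $r(E)\to0$ as $|E|\to\infty$.
\end{enumerate}
\end{theorem}

It remains to see that $\cA$ is not empty. This is where we use that the rows of a Laplacian sum to zero.

\begin{theorem}[Extended states around zero]\label{thm:low}
Let $m$ satisfy Condition \textbf{C2} and $I(m)<\infty$, and suppose that $m$ gives infinite mass to both half-lines. Then there is $E_->0$ such that $(-E_-,E_-)\subset\cA$. Almost surely $H$ is purely absolutely continuous on this interval.
\end{theorem}

Let us state what these results leave open. We do not show that $r$ crosses the value one only once on each half-line. On the set $\{r=1\}$ we exclude absolutely continuous spectrum but not singular continuous spectrum. Theorem \ref{thm:low} does not cover conductances of one sign. Finally, localization is proved for the limit operator, not for individual eigenvectors of $L_n$.

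\subsection{Outline}
Section \ref{sec:op} constructs $H$ and reduces its spectral type to the behavior of $h$ on the real axis. Section \ref{sec:reg} gives estimates on the law of $h(E)$ which are uniform in $E$.

In Section \ref{sec:res} we show that, outside $\cA$, a spherical average of the transfer matrices along paths of the tree stays bounded. A single edge of small conductance $c$ contributes $|c|\log(1/|c|)$ to this average, which gives Theorem \ref{thm:threshold}(i). Section \ref{sec:edge} proves the converse, Theorem \ref{thm:edge}. Fractional moments of order $s<1$ would require $\int_{|x|\le1}|x|^sdm<\infty$, so both directions are carried out at the exponent one. In Section \ref{sec:low} we prove Theorem \ref{thm:low} from the conservation of current at energy zero. The appendices contain the local convergence and the standard results that we quote.

Transfer operators such as \eqref{eq:T} go back to Abou-Chacra, Anderson and Thouless \cite{AAT}, and are central in \cite{TBT,ABL,AL}. The idea that rare resonances force absolutely continuous spectrum, and the use of a quantile of the imaginary part of the resolvent to prove it, are due to Aizenman and Warzel \cite{AW}. Our version lets the level of the quantile tend to zero, which makes the second moment estimate immediate. The spherical average is Harish-Chandra's function on $\SL$. Harmonic analysis on this group was used in a different way in \cite{BO} to exclude absolutely continuous spectrum.

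\subsection{Corollaries}
The first corollary is the phase diagram for L\'evy matrices. It follows at once from the three theorems and Remark \ref{rem:examples}(i).

\begin{corollary}\label{cor:Levy}
Let $m=m_{\alpha,\theta}$. The following hold almost surely.
\begin{enumerate}
\item[(i)] If $1\le\alpha<2$ and $\theta\in[0,1]$, the spectrum of $H$ is $\RR$ and is purely absolutely continuous.
\item[(ii)] If $0<\alpha<1$ and $0<\theta<1$, there are deterministic $0<E_-\le E_+<\infty$ such that $H$ is purely absolutely continuous on $(-E_-,E_-)$ and pure point outside $[-E_+,E_+]$. Both parts of the spectrum are nonempty.
\end{enumerate}
\end{corollary}

The second corollary returns to the matrices. It applies with $J=\RR$ in case (i) above, and with $J=(-E_-,E_-)$ in case (ii).

\begin{corollary}\label{cor:vectors}
Let $\{A_n\}$ be a L\'evy--Khintchine ensemble with characteristics $(0,b,m)$, where $m$ satisfies Condition \textbf{C2}. Let $(\lambda_k,u_k)_{k\le n}$ be the eigenvalues and any orthonormal eigenvectors of $-L_n$. If $J$ is an open interval contained in $\cA$, then for every $\delta>0$,
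\[
\frac1n\,\EE\,\#\{k:\ \lambda_k\in J,\ \|u_k\|_\infty>\delta\}\longrightarrow0 .
\]
\end{corollary}

\begin{proof}
Let $\mu_{n,i}$ be the spectral measure of $-L_n$ at $e_i$, and let $J'\subset J$ be a compact interval. If $\lambda_k\in J'$ and $|u_k(i)|>\delta$, then $\mu_{n,i}$ has an atom of mass at least $\delta^2$ in $J'$. Each $i$ arises in this way for at most $\delta^{-2}$ values of $k$.

The set of probability measures with such an atom is weakly closed. By Lemma \ref{lem:type} it almost surely does not contain $\mu_\varnothing$. Exchangeability and Lemma \ref{lem:local} now give the claim with $J'$ in place of $J$.

By Lemma \ref{lem:type} again, $\EE\mu_\varnothing$ has no atoms. So the expected fraction of eigenvalues in $J\setminus J'$ converges to $\EE\mu_\varnothing(J\setminus J')$, which tends to zero as $J'$ exhausts $J$.
\end{proof}

\section{The operator on the Poisson weighted infinite tree}\label{sec:op}

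Condition \textbf{C2} is assumed from now on.

\subsection{Self-adjointness}
We use the criterion of \cite[Appendix A]{BCC}, and include the proof because $m$ need not be stable or have finite variation.

\begin{lemma}\label{lem:sa}
Almost surely $H$ is essentially self-adjoint.
\end{lemma}

\begin{proof}
Let $\tau_v(a)$ be the least $t\ge0$ with $\sum_{j>t}c_{vj}^2\le a$. At the root, let $N_k$ be the number of conductances of modulus greater than $2^{-k}$, and let $R_k$ be the sum of the squares of the others. Then
\[
\tau_\varnothing(1)\le N_0+\sum_{k\ge0}N_{k+1}\one_{\{R_k>1\}} .
\]
We have $\|N_k\|_2=O(4^k)$. For large $k$, the exponential Markov inequality gives
\[
\PP(R_k>1)\le\exp\Big(-4^k+2\cdot4^k\int_{|x|\le2^{-k}}x^2dm\Big)\le e^{-4^k/2}.
\]
Hence $\EE\tau_\varnothing(1)<\infty$, and by dominated convergence $\EE\tau_\varnothing(a)<1$ for some $a$.

Starting from any vertex and repeatedly keeping the first $\tau_v(a)$ children therefore produces a finite tree. So $\NN^f$ is exhausted by finite subtrees $S\ni\varnothing$ such that $\sum_{j:vj\notin S}c_{vj}^2\le a$ for all $v\in S$. If $H^*u=\pm iu$, then
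\[
\sum_{v\in S}|u(v)|^2=\Big|\Im\sum_{v\in S,\ vj\notin S}c_{vj}\overline{u(v)}u(vj)\Big|\le\sqrt a\,\|u\|\,\|u\one_{S^c}\| .
\]
Letting $S$ grow gives $u=0$.
\end{proof}

\subsection{The recursion along a path}
Let $h_v$ be the field of the subtree of descendants of $v$, in which the diagonal entry at $v$ is $d_v$. Put
\[
t(c,f)=\frac c{c+f},\qquad g(c,f)=\frac{cf}{c+f}=c-\frac{c^2}{c+f},\qquad g_v=g(c_v,h_v).
\]
The edges at the root form a bounded operator, so the Schur complement formula gives
\begin{equation}\label{eq:rec}
h(z)=d_\varnothing-z-\sum_j\frac{c_j^2}{c_j+h_j(z)},\qquad\Im z>0 .
\end{equation}
Up to a change of variables, this is the recursive equation in Theorem \ref{thm:CO}. It shows that attaching a new child to the root, with conductance $c$ and field $f$, adds $g(c,f)$ to $h$. All the $h_v$ and $g_v$ lie in the lower half-plane.

Let $\MM_k$ be the $\sigma$-finite measure under which $(c_1,\dots,c_k)$ is distributed according to $m^{\otimes k}$ and $\cT_0,\dots,\cT_k$ are independent copies of $\cT$. Call their roots $v_0,\dots,v_k$, and join $v_{i-1}$ to $v_i$ by an edge of conductance $c_i$. Iterating Mecke's formula \cite[Theorem 4.1]{LP} gives
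\begin{equation}\label{eq:Mecke}
\EE\sum_{|x|=k}\Phi(\cT,\varnothing,x)=\int\Phi(\text{joined tree},v_0,v_k)\,d\MM_k
\end{equation}
for every measurable $\Phi\ge0$ which does not depend on the labelling.

Write $V_i$ for the field of $\cT_i$. In the joined tree rooted at $v_0$,
\begin{equation}\label{eq:path}
h_{v_k}=V_k,\qquad h_{v_{i-1}}=V_{i-1}+g(c_i,h_{v_i}).
\end{equation}
Define
\[
\sU(v)=\begin{pmatrix}1&v\\0&1\end{pmatrix},\qquad \sL(c)=\begin{pmatrix}1&0\\1/c&1\end{pmatrix},\qquad \psi(x)=\prod_{\varnothing<v\le x}t(c_v,h_v),
\]
where the product runs over the path from the root to $x$. Then \eqref{eq:path} reads
\begin{equation}\label{eq:M}
M\binom{h_{v_k}}1=\frac1{\psi(v_k)}\binom{h_{v_0}}1,\qquad M=\sU(V_0)\sL(c_1)\cdots\sU(V_{k-1})\sL(c_k).
\end{equation}

\subsection{Boundary values and spectral type}

\begin{lemma}\label{lem:boundary}
There are a sequence $\delta_l\downarrow0$ and a Borel set $\cR\subset\RR$ of full measure such that the following hold almost surely for each $E\in\cR$. All $h_v(E)$ and $c_v+h_v(E)$ exist, are finite and are nonzero, and
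\begin{equation}\label{eq:realrec}
h(E)=d_\varnothing-E-\lim_{l\to\infty}\sum_{|c_j|>\delta_l}\frac{c_j^2}{c_j+h_j(E)} .
\end{equation}
Moreover, if $E\in\cR\setminus\cA$, then $h(E)$ is almost surely real.
\end{lemma}

\begin{proof}
The functions $1/h_v$ and $1/(c_v+h_v)$ are Stieltjes transforms of probability measures. So the first claim follows from Lemma \ref{lem:Kol} and Fubini's theorem.

Choose $\delta_l$ with $\int_{|x|\le\delta_l}x^2dm\le4^{-l}$. The terms of \eqref{eq:rec} with $|c_j|\le\delta_l$ add up to the Stieltjes transform of a measure of expected mass at most $4^{-l}$. By Lemma \ref{lem:Kol}, its boundary value exceeds $2^{-l}$ in modulus on a set of $dE\otimes\PP$ measure at most $C2^{-l}$. The Borel--Cantelli lemma gives \eqref{eq:realrec}.

In particular,
\begin{equation}\label{eq:Im}
\Im h(E)=\sum_j\Im g_j(E)=\sum_j|t(c_j,h_j(E))|^2\,\Im h_j(E).
\end{equation}
The root has infinitely many children, and their fields are i.i.d. So if $\Im h(E)<0$ with positive probability, then $\Im h(E)<0$ almost surely.
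\end{proof}

From now on $E\in\cR$, and fields without an argument are evaluated at $E$.

\begin{lemma}\label{lem:type}
Let $B\subset\RR$ be a deterministic Borel set.
\begin{enumerate}
\item[(i)] If $|B\setminus\cA|=0$, then almost surely $H$ is purely absolutely continuous on $B$.
\item[(ii)] If for almost every $E\in B$ we have $\int(x-E)^{-2}d\mu_\varnothing(x)<\infty$ almost surely, then almost surely $H$ is pure point on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $\MM_1$ the operator is $H_0\oplus H_1+c_1\langle\varphi,\cdot\rangle\varphi$, where $H_i$ is the operator of $\cT_i$ and $\varphi=\delta_{v_0}-\delta_{v_1}$. The spectral measure of $H_0\oplus H_1$ at $\varphi$ is a sum of two copies of $\mu_\varnothing$. Since $m$ is absolutely continuous, Lemma \ref{lem:rank} shows that the spectral measure at $\varphi$ has the asserted type on $B$, $\MM_1$-almost everywhere.

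By \eqref{eq:Mecke}, almost surely the same is true of $\delta_\varnothing-\delta_j$ for all $j\in\NN$. The vectors with this property form a closed subspace. This subspace contains $\delta_\varnothing=\lim_l l^{-1}\sum_{j\le l}(\delta_\varnothing-\delta_j)$. Finally, $\MM_k$ is invariant under reversal of the path. So \eqref{eq:Mecke} transfers the property from $\delta_\varnothing$ to every $\delta_x$.
\end{proof}

\section{Regularity of the field}\label{sec:reg}

We use repeatedly that
\begin{equation}\label{eq:small}
|g(c,f)-c|\le|c|/2\qquad\text{whenever }|c|\le|f|/3 .
\end{equation}

\begin{lemma}\label{lem:density}
There are $a_0\in(0,1]$ and $C$ such that, for all $E\in\cR$, we have $\PP(|h|\ge a_0)\ge1/2$, and $\Re h$ has a density $\rho_E$ which vanishes at infinity and satisfies $\|\rho_E\|_\infty+\|\rho_E'\|_\infty\le C$.
\end{lemma}

\begin{proof}
Let $a>0$ satisfy $\PP(|h|\ge a)\ge1/2$. Fix $u\in\RR$, and put $s=\min(1,a/3,1/|u|)$. The children with $\eps<|c_j|\le s$ and $|h_j|\ge a$ contribute a compound Poisson sum to $h$, which is independent of the remainder. For these children, \eqref{eq:small} gives $|uc_j|/2\le|u\Re g_j|\le3/2$. Also $1-\cos y\ge y^2/3$ for $|y|\le3/2$. Letting $\eps\downarrow0$ and using \eqref{eq:Orey}, we get
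\begin{equation}\label{eq:char}
|\EE e^{iu\Re h}|\le\exp\Big(-\frac{u^2}{24}\int_{|c|\le s}c^2dm\Big)\le\exp(-\kappa u^2s^{2-\beta}).
\end{equation}

Take $a$ to be a median of $|h|$. If $a\le1$, then Lemma \ref{lem:Esseen} and \eqref{eq:char} give
\[
\tfrac12\le\PP(|\Re h|\le a)\le Ca\int_\RR e^{-\kappa u^2a^{2-\beta}}du\le Ca^{\beta/2}.
\]
So the median is at least some constant $a_0\in(0,1]$. With $a=a_0$, the right side of \eqref{eq:char} is $\exp(-\kappa|u|^\beta)$ for $|u|\ge3/a_0$. Fourier inversion gives the remaining claims.
\end{proof}

\begin{lemma}\label{lem:tight}
For $E\in\cR$, real $c\ne0$ and $w$, and $R\ge1$,
\begin{equation}\label{eq:moment}
\big\|\min\big(1,|g(c,h+w)|/R\big)\big\|_{L^{3/2}(\PP)}\le\min\big(1,C|c|/\sqrt R\big).
\end{equation}
Suppose that $m$ has finite variation, and let $\eps(R)$ be the $m$-integral of the right side. Then $\eps(R)\to0$ as $R\to\infty$, and
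\begin{equation}\label{eq:sum}
h=-E+\sum_jg_j,\qquad\PP\Big(\sum_j|g_j|>R\Big)\le\eps(R).
\end{equation}
\end{lemma}

\begin{proof}
We have $\min(1,|g(c,f)|/R)\le|c|/R+|c|R^{-1/2}|c+\Re f|^{-1/2}$. Lemma \ref{lem:density} bounds $\EE|c+w+\Re h|^{-3/4}$, so \eqref{eq:moment} follows. Next,
\[
\PP\Big(\sum_j|g_j|>R\Big)\le\EE\sum_j\min(1,|g_j|/R)\le\eps(R),
\]
and $\eps(R)\to0$ by dominated convergence. So the series converges absolutely, and \eqref{eq:realrec} gives the identity in \eqref{eq:sum}.
\end{proof}

\begin{lemma}\label{lem:positive}
If $E\in\cR\setminus\cA$ lies in the interior of $\Sigma$, then $\rho_E>0$ almost everywhere.
\end{lemma}

\begin{proof}
Here $h$ is real. Let $\nu$ be its law, and let $\Pi$ be the image of $m\otimes\nu$ under $g$. By \eqref{eq:Mecke} and \eqref{eq:path}, $\nu*\Pi\ll\nu$. Hence $A=\supp\nu$ is stable under addition of $g(c,f)$, for $c\in\supp m$ and $f\in A\setminus\{-c\}$.

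Replacing $H$ by $-H$ if necessary, we may assume that $\supp m$ contains arbitrarily small positive numbers. By \eqref{eq:small}, $A$ is then stable under arbitrarily small positive translations. Since $A$ is closed, $A+[0,\infty)\subset A$. If some admissible $g(c,f)$ is negative, it follows that $A=\RR$.

Suppose that none is negative. Since $g(c,f)\to c$ as $f\to\infty$, the measure $m$ is carried by $(0,\infty)$. Since $g(c,f)<0$ for $-c<f<0$, we have $A\subset[0,\infty)$. Then \eqref{eq:realrec} gives $0\le h\le d_\varnothing-E$ almost surely. This is impossible, because $E$ is interior to the support of $d_\varnothing$. Thus $A=\RR$.

As $\rho_E$ is continuous, $\Pi$ dominates a multiple of Lebesgue measure on some open interval $U$. So $\nu*\Pi$ dominates a multiple of $\nu(x-U)\,dx$, whose density is positive everywhere. The claim follows from $\nu*\Pi\ll\nu$.
\end{proof}

\section{Resonances and the proof of Theorem \ref{thm:threshold}(i)}\label{sec:res}

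For $M\in\SL$, let $\Xi(M)$ be the average of $|M\zeta|^{-1}$ over unit vectors $\zeta\in\RR^2$. With $F_0(\xi)=(1+\xi^2)^{-1/2}$, this is
\begin{equation}\label{eq:Xi}
\Xi(M)=\frac1\pi\int_\RR\frac{F_0(\xi)}{|M(\xi,1)^{\mathsf T}|}\,d\xi .
\end{equation}
For a measure $\tau$ on $\SL$, write $\Xi(\tau)=\int\Xi\,d\tau$. Let $\gamma$ be the image of $\rho_E(v)\,dv\,dm(c)$ under $(v,c)\mapsto\sU(v)\sL(c)$. Let $\gamma_R$ be the finite measure obtained by restricting to $1/R\le|c|\le R$.

\begin{proposition}\label{prop:res}
If $E\in\cR\setminus\cA$ lies in the interior of $\Sigma$, then
\[
\sup_{k\ge1}\Xi(\gamma^{*k})<\infty .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: resonances cannot be frequent.} We claim that, for all $k$ and $R$,
\begin{equation}\label{eq:step1}
\inf_{\zeta\in\RR^2,\ |\zeta|=1}\gamma_R^{*k}\{M:|M\zeta|^2<1/2\}\le1 .
\end{equation}

In this step the fields are evaluated at $z=E+i\eta$. For $f$ in the lower half-plane, put
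\[
Y(f)=\frac{-\Im f}{1+|f|^2},\qquad\zeta_f=\frac{(f,1)^{\mathsf T}}{\sqrt{1+|f|^2}} .
\]
The form $(p,q)\mapsto-\Im(p\bar q)$ on $\CC^2$ is preserved by $\sL(c)$, and is not decreased by $\sU(V)$ when $\Im V\le0$. Let $M_x$ be the matrix \eqref{eq:M} of the path from the root to $x$. Then
\begin{equation}\label{eq:Y}
Y(h)\ge Y(h_x)\,|M_x\zeta_{h_x}|^{-2}.
\end{equation}

Fix $p\in(0,1)$, and choose $\eps=\eps(\eta)>0$ with $\PP(Y(h)>\eps)\le p\le\PP(Y(h)\ge\eps)$. Using an independent uniform variable at each $x$ with $|x|=k$, define i.i.d.\ events $B_x$ of probability exactly $p$. We require that $B_x$ implies $Y(h_x)\ge\eps$, and that it depends only on this variable and the subtree at $x$.

Let $N$ be the number of $x$ with $|x|=k$ whose path has all its conductances of modulus in $[1/R,R]$. Then $\EE N^2<\infty$. Let $Z$ count those among them for which $B_x$ holds and $|M_x\zeta_{h_x}|^2<1/2$. By \eqref{eq:Y}, $Z\ge1$ forces $Y(h)>\eps$. The events $B_x$ are independent of the first $k$ generations. So
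\[
p\ge\PP(Z\ge1)\ge\EE Z-\tfrac12\EE Z(Z-1)\ge\EE Z-p^2\,\EE N^2 .
\]
By \eqref{eq:Mecke}, $\EE Z/p$ is the measure of the event $\{|M\zeta_f|^2<1/2\}$. Here $M$ is the matrix \eqref{eq:M} with restricted conductances, and $f$ is independent of $M$ and has the law of $h_x$ given $B_x$.

Now let $\eta\downarrow0$ with $p$ fixed. The distribution of $M$ converges weakly to $\gamma_R^{*k}$. Since $h(E)$ is real, $Y(f)\to0$ in probability. So along a subsequence the law of $f$ converges, on the Riemann sphere, to a law on $\RR\cup\{\infty\}$. The event above is open. Therefore the left side of \eqref{eq:step1} is at most $1+p\,\EE N^2$. Letting $p\downarrow0$ proves the claim.

\emph{Step 2: smoothing.} For $c,c'\ne0$, the lower left entry of
\[
\sU(v)\sL(c)\sU(v')\sL(c')\sU(v'')
\]
is $(c+c'+v')/(cc')$. It follows that $(v,v',v'')$, with $v'\ne-c-c'$, smoothly parametrizes the matrices in $\SL$ whose lower left entry is nonzero.

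Fix $R_0$ with $\gamma_{R_0}\ne0$. By Lemma \ref{lem:positive}, $\gamma_{R_0}^{*3}$ has an almost everywhere positive density with respect to Haar measure. Truncate this density to a function in $L^1\cap L^2$. The convolution of that function with itself is continuous and strictly positive. Hence $\gamma_{R_0}^{*6}\ge\sigma$, where $\sigma$ is a positive multiple of Haar measure on $\{\|M\|\le2\}$. The measure $\sigma$ depends on $E$, and it is invariant under rotations on both sides.

\emph{Step 3: amplification.} Suppose that $\Xi(\gamma^{*k})>\Xi(\sigma)^{-2}$ for some $k$. By monotone convergence there are $R\ge R_0$ and a compactly supported $\gamma'\le\gamma_R^{*k}$ with $\Xi(\gamma')>\Xi(\sigma)^{-2}$. Put
\[
\tau=\sigma*\gamma'*\sigma\le\gamma_R^{*(k+12)}.
\]
For a unit vector $\zeta$ and $M$ distributed according to $\sigma$, the law of $|M\zeta|$ does not depend on $\zeta$. The direction of $M\zeta$ is uniform and independent of $|M\zeta|$. Therefore $\Xi(\tau)=\Xi(\sigma)^2\Xi(\gamma')>1$.

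By rotation invariance, the probability measure
\[
Q(ds)=\Xi(\tau)^{-1}e^{-s}\,\tau\{M:\log|M\zeta|\in ds\}
\]
does not depend on $\zeta$. It is compactly supported and nondegenerate. It is also symmetric. Indeed, the map $\zeta\mapsto M\zeta/|M\zeta|$ of the circle has Jacobian $|M\zeta|^{-2}$, so
\[
\int\phi(\log|M\zeta|)\,\frac{d\zeta}{|M\zeta|}=\int\phi(-\log|M^{-1}\zeta|)\,\frac{d\zeta}{|M^{-1}\zeta|},
\]
and $M^{-1}$ has the same singular values as $M$.

Let $W_l$ be a sum of $l$ independent variables of law $Q$. For every unit vector $\zeta$,
\begin{align*}
\tau^{*l}\{M:|M\zeta|^2<1/2\}&=\Xi(\tau)^l\,\EE\big[e^{W_l};\,W_l<-\tfrac12\log2\big]\\
&\ge\Xi(\tau)^le^{-\sqrt l}\,\PP\big(-\sqrt l\le W_l\le-1\big).
\end{align*}
By the central limit theorem this tends to infinity with $l$, which contradicts \eqref{eq:step1}. Hence $\Xi(\gamma^{*k})\le\Xi(\sigma)^{-2}$ for all $k$.
\end{proof}

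\subsection{Proof of Theorem \ref{thm:threshold}(i)}
For $|c|\le|\xi|\le1$ we have $|\sL(c)(\xi,1)^{\mathsf T}|\le3|\xi|/|c|$. So \eqref{eq:Xi} gives
\[
\Xi(\sU(v)\sL(c))\ge\|\sU(v)\|^{-1}\,\Xi(\sL(c))\ge\kappa\|\sU(v)\|^{-1}|c|\log(1/|c|),\qquad|c|\le1.
\]
If $I(m)=\infty$, then $\Xi(\gamma)=\infty$ for every $E\in\cR$. By Proposition \ref{prop:res}, almost every $E\in\Sigma$ belongs to $\cA$. Thus the spectrum of $H$ contains $\Sigma$, and we saw in Section 2 that it is contained in $\Sigma$. Lemma \ref{lem:type}(i) with $B=\Sigma$ completes the proof.\qed

\section{Proof of Theorem \ref{thm:edge} and Theorem \ref{thm:threshold}(ii)}\label{sec:edge}

Assume that $I(m)<\infty$. Then $m$ has finite variation. Define
\[
K_cF(\xi)=|t(c,\xi)|F(g(c,\xi)),\qquad K=\int K_c\,dm(c),\qquad Pf(\xi)=\int f(\xi+v)\rho_E(v)\,dv .
\]
Then $T:=T_E=PK$. By induction on $k$, we have $(KP)^kF_0(\xi)=\int|M(\xi,1)^{\mathsf T}|^{-1}d\gamma^{*k}(M)$. Hence
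\begin{equation}\label{eq:XiK}
\pi\,\Xi(\gamma^{*k})=\langle F_0,(KP)^kF_0\rangle .
\end{equation}
If $E\notin\cA$, the fields are real. Then \eqref{eq:Mecke} and \eqref{eq:M} give, for $\phi\ge0$,
\begin{equation}\label{eq:psiK}
\EE\Big[F_0(h)\sum_{|x|=k}|\psi(x)|\,\phi(h_x)\Big]=\langle\rho_E\phi,(KP)^kF_0\rangle .
\end{equation}

\subsection{The transfer operator}
Give $X$ the norm $\|F\|_2+\|F\|_\infty$, and let $X'=L^1(\RR)+L^2(\RR)$ with its usual norm. The pairing of $X$ with $X'$ is bounded. Let $K^R$ be the part of $K$ with $1/R\le|c|\le R$, and let $\chi_a=\one_{[-a,a]}$.

\begin{lemma}\label{lem:operator}
The operators $K:X\to X'$ and $P:X'\to X$ are bounded, uniformly in $E\in\cR$, and $\|K-K^R\|\to0$ as $R\to\infty$. The operator $T_E$ is compact, and $\|T_E^2\|\to0$ as $|E|\to\infty$.
\end{lemma}

\begin{proof}
The substitution $w=g(c,\xi)$ has $dw=t^2d\xi$ and $t=(c-w)/c$. So $K_c$ is an isometry of $L^2$, and for every Borel set $B$,
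\begin{equation}\label{eq:L1}
\int_B|K_cF|\,d\xi=\int_{g(c,B)}\frac{|c|}{|c-w|}\,|F(w)|\,dw .
\end{equation}
Also,
\begin{equation}\label{eq:tail}
|K_cF(\xi)|\le2|c|\,\|F\|_\infty/|\xi|\qquad\text{for }|\xi|\ge2|c| .
\end{equation}

Let $|c|\le1$. For $|\xi|\le2$ we have $|c-w|\ge c^2/3$. So \eqref{eq:L1} bounds the $L^1$ norm of $K_cF$ on $[-2,2]$ by $C|c|\log(e/|c|)\|F\|_X$. By \eqref{eq:tail}, its $L^2$ norm on the complement is at most $2|c|\|F\|_X$. Thus
\[
\|K_c\|_{X\to X'}\le C|c|\log(e/|c|)\quad\text{if }|c|\le1,\qquad\|K_c\|_{X\to X'}\le1\quad\text{for all }c .
\]
Since $I(m)<\infty$, this proves the claims about $K$. Young's inequality gives $\|P\|\le C(\|\rho_E\|_1+\|\rho_E\|_\infty)$, which is bounded by Lemma \ref{lem:density}.

Approximating $K$ by $K^R$ and using \eqref{eq:tail}, we obtain
\begin{equation}\label{eq:far}
\|(1-\chi_a)K\|_{X\to X'}\longrightarrow0\qquad\text{as }a\to\infty .
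\end{equation}
The map $w\mapsto\rho_E(w-\cdot)$ is continuous from $[-a,a]$ to $X$. Hence $P\chi_a:X'\to X$ is compact, and by \eqref{eq:far} so is $T$.

For the last claim, fix $\delta>0$. If $|c|\le R$ and $a'\ge2R$, then \eqref{eq:L1} and the Cauchy--Schwarz inequality give $\|K_c(1-\chi_{a'})F\|_1\le CR\,a'^{-1/2}\|F\|_2$. Choose first $R$ and then $a'$ large. We get
\[
\|KF\|_{X'}\le\delta\|F\|_X+C_\delta\|\chi_{a'}F\|_\infty .
\]
Next choose $a$ so that the norm in \eqref{eq:far} is at most $\delta$.

By \eqref{eq:sum}, the variables $\Re h+E$ are tight, uniformly in $E$. Their densities are uniformly Lipschitz. So $\sup_{|v|\le a+a'}\rho_E(v)\to0$ as $|E|\to\infty$, and therefore $\|\chi_{a'}P\chi_a\|_{X'\to L^\infty}\to0$. Writing
\[
KPK=KP\chi_aK+KP(1-\chi_a)K,
\]
we find $\limsup_{|E|\to\infty}\|KPK\|\le C\delta$. As $\delta$ is arbitrary and $T^2=P(KPK)$, the lemma follows.
\end{proof}

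Since $r(E)^2\le\|T_E^2\|$, this proves Theorem \ref{thm:edge}(iii).

\subsection{The delocalized phase}

\begin{lemma}\label{lem:A}
If $E\in\cR\cap\cA$, then $r(E)>1$.
\end{lemma}

\begin{proof}
Put $y=-\Im h>0$ and
\[
u(\xi)=\EE\frac{\sqrt y}{|h-\xi|},\qquad\xi\in\RR .
\]
Then $u>0$, and $\|u\|_2\le\sqrt\pi$ by Minkowski's inequality. Also $u(\xi)\le\EE|\Re h-\xi|^{-1/2}\le C$. So $u\in X$.

Let $y_j=-\Im g_j>0$. Let $h^{(j)}=h-g_j$, which is the field of the tree without its $j$th branch. By \eqref{eq:Im}, $\sqrt y<\sum_j\sqrt{y_j}$. Since $g_j$ and $h^{(j)}$ both lie in the lower half-plane,
\[
\frac{\sqrt y}{|h-\xi|}<\sum_j\frac{\sqrt{y_j}}{|g_j+\Re h^{(j)}-\xi|}.
\]
Integrate this against a nonzero $f\ge0$ in $X'$, and use \eqref{eq:Mecke} with $k=1$. This gives
\[
\langle u,f\rangle<\int\EE\int\frac{\sqrt{-\Im g(c,h)}}{|g(c,h)-w|}\,Pf(w)\,dw\,dm(c).
\]
Now substitute $w=g(c,\xi)$, and use the identities
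\[
-\Im g(c,h)=|t(c,h)|^2y,\qquad g(c,h)-g(c,\xi)=t(c,h)\,t(c,\xi)\,(h-\xi).
\]
We obtain
\begin{equation}\label{eq:sub}
\langle u,f\rangle<\langle u,KPf\rangle .
\end{equation}

Iterating from $f=F_0$ gives $0<\langle u,F_0\rangle\le\langle u,KT^kPF_0\rangle\le C\|T^k\|$ for all $k$. So $r(E)\ge1$. By Lemma \ref{lem:KR} there is a nonzero $F\ge0$ in $X$ with $TF=r(E)F$. Then $f=KF$ satisfies $KPf=r(E)f$, and \eqref{eq:sub} gives $r(E)>1$.
\end{proof}

\begin{lemma}\label{lem:notA}
If $E\in\cR\setminus\cA$ lies in the interior of $\Sigma$, then $r(E)\le1$.
\end{lemma}

\begin{proof}
Suppose that $r(E)>1$. Multiply $\rho_E$ by a continuous cutoff with values in $[0,1]$, equal to one on $[-R/2,R/2]$ and supported in $[-R,R]$. Let $P^R$ be the corresponding operator, and put $T^R=P^RK^R$.

As in Lemma \ref{lem:operator}, $T^R$ is compact, and $T^R\to T$ in norm. By Lemma \ref{lem:KR}, for large $R$ there are $r'>1$ and a nonzero $F\ge0$ in $X$ with
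\[
TF\ge T^RF=r'F .
\]
By \eqref{eq:tail} and the cutoff, $T^RF$ is $O(1/|\xi|)$ at infinity. So $F$ is bounded by a multiple of $F_0$. In turn, $F_0$ is bounded by a multiple of $PF_0$. After rescaling $F$, we may assume that $F\le PF_0$. Then \eqref{eq:XiK} gives
\[
\pi\,\Xi(\gamma^{*(k+1)})=\langle F_0,KT^kPF_0\rangle\ge r'^{\,k}\langle F_0,KF\rangle\longrightarrow\infty .
\]
This contradicts Proposition \ref{prop:res}.
\end{proof}

We have $\cA\subset\Sigma$, because $\Sigma$ contains the spectrum. So Lemmas \ref{lem:A}, \ref{lem:notA} and \ref{lem:type}(i) prove Theorem \ref{thm:edge}(i).

\subsection{The localized phase}
Let $E\in\cR$ with $r(E)<1$. By Lemma \ref{lem:A}, $E\notin\cA$. So \eqref{eq:psiK} applies, and gives
\[
\EE\Big[F_0(h)\sum_{x\ne\varnothing}|\psi(x)|\Big]=\sum_{k\ge0}\langle\rho_E,KT^kPF_0\rangle\le C\sum_{k\ge0}\|T^k\|<\infty .
\]
Hence almost surely $\psi\in\ell^1\subset\ell^2$.

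Let $v\ne\varnothing$ have parent $v'$. By \eqref{eq:realrec} applied at $v$,
\[
(d_v+c_v-E)\psi(v)-c_v\psi(v')-\sum_jc_{vj}\psi(vj)=(h_v+c_v)\psi(v)-c_v\psi(v')=0 .
\]
At the root the corresponding expression equals $h$. By Lemma \ref{lem:sa}, $\psi$ therefore lies in the domain of $H$, and $(H-E)\psi=h\delta_\varnothing$. Consequently
\[
\int(x-E)^{-2}\,d\mu_\varnothing(x)\le\|\psi\|^2/h^2<\infty .
\]
Lemma \ref{lem:type}(ii) now gives Theorem \ref{thm:edge}(ii).

By parts (ii) and (iii) of that theorem, $H$ is pure point outside a deterministic interval $[-E_+,E_+]$. The diagonal entries $d_j+c_j$, $j\in\NN$, are almost surely unbounded, so the spectrum is unbounded too. This proves Theorem \ref{thm:threshold}(ii).\qed

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

Suppose that $E\in\cR\setminus\cA$ and $|E|\le1$. We show that this is impossible when $|E|$ is small. Note that $\Sigma=\RR$ and that all fields are real.

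Since $g_j=t(c_j,h_j)h_j$, identity \eqref{eq:sum} at $E=0$ says that the current $\psi(v)h_v$ entering $v$ equals the sum of the currents entering its children. When these have different signs, the sum of their absolute values is strictly larger. We prove that this gain accumulates exponentially, and that it outweighs the loss caused by a small $E\ne0$.

Let $S^\pm(\cT)$ be the sums of the positive and of the negative parts of the $g_j$, $j\in\NN$. Put $S(\cT)=S^+(\cT)+S^-(\cT)$.

\begin{lemma}\label{lem:S}
Uniformly in $E\in\cR\setminus\cA$, we have $\PP(S^\pm(\cT)<\delta)\to0$ as $\delta\downarrow0$, and $\EE S(\cT)^{-p}\le C_p$ for every $p>0$.
\end{lemma}

\begin{proof}
Consider the children with $|h_j|\ge a_0$ and $|c_j|\le a_0/3$. Their conductances form a Poisson process of intensity at least $m/2$ on $[-a_0/3,a_0/3]$, and $g_j/c_j\ge1/2$ by \eqref{eq:small}. Hence
\[
\PP(S^+<\delta)\le\exp\big(-\tfrac12m((2\delta,a_0/3])\big)\to0,
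\]
and similarly for $S^-$. For $u\ge3/a_0$, \eqref{eq:Orey} gives
\[
\EE e^{-uS}\le\exp\Big(-\frac12\int_{|c|\le1/u}\big(1-e^{-u|c|/2}\big)dm\Big)\le\exp(-\kappa u^\beta).
\]
Integrating against $u^{p-1}du$ bounds the negative moments.
\end{proof}

\subsection{A random path}
Let $S_v=\sum_j|g_{vj}|$. Choose a path from the root by stepping from $v$ to $vj$ with probability $|g_{vj}|/S_v$, and let $\Theta(x)$ be the probability that it passes through $x$. From $g_{vj}=t(c_{vj},h_{vj})h_{vj}$ we get
\begin{equation}\label{eq:flow}
|\psi(x)h_x|=|h|\,\Theta(x)\prod_{\varnothing\le v<x}\frac{S_v}{|h_v|}.
\end{equation}
By \eqref{eq:Mecke}, the joint law of the tree and the first $k$ steps of the path is the probability measure $\QQ_k=\Theta(v_k)\,\MM_k$.

Fix $0<\delta<1/2$ and $R\ge1$, to be chosen below. Call a tree \emph{balanced} if $S^+$ and $S^-$ both lie in $[\delta,R]$. Call an index $i<k$ \emph{good} if $\cT_i$ is balanced and $|g_{v_{i+1}}|\le R$. Put
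\[
\omega=\frac{2\delta}{3R},\qquad\ell_i=\log\Big(1+\frac{2|E|}{S(\cT_i)}\Big).
\]
We always have $S_{v_i}=S(\cT_i)+|g_{v_{i+1}}|$ and $|h_{v_i}|\le S_{v_i}+|E|$. If $i$ is good, then $S_{v_i}\le3R$ and
\[
|h_{v_i}|\le S_{v_i}-2\delta+|E|\le(1-\omega)S_{v_i}+|E|\le4R .
\]
Since $\omega\le1/2$, in all cases
\begin{equation}\label{eq:gain}
\log\frac{S_{v_i}}{|h_{v_i}|}\ge\omega\one_{\{i\text{ good}\}}-\ell_i .
\end{equation}

\begin{lemma}\label{lem:exp}
There is a constant $C_0\ge1$ with the following property. For every $A\ge1$ one can choose $\delta$ and $R$, and then for every $q\ge1$ one can choose $E_-\in(0,1]$, such that for $|E|<E_-$ and all $k$,
\[
\int\prod_{i<k}A^{\one_{\{i\text{ not good}\}}}e^{q\ell_i}\,d\QQ_k\le C_0^k .
\]
\end{lemma}

\begin{proof}
The probability of the step from $v_i$ to $v_{i+1}$ is at most $(1+1/S(\cT_i))\min(1,|g_{v_{i+1}}|)$. So the integral is at most
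\[
\int\prod_{i<k}\Phi(\cT_i)\,\Psi(g_{v_{i+1}})\,d\MM_k,
\]
where
\[
\Phi=\Big(1+\frac1S\Big)\Big(1+\frac{2|E|}S\Big)^qA^{\one_{\{\text{not balanced}\}}},\qquad\Psi(w)=\min(1,|w|)+A\min(1,|w|/R).
\]

By Lemmas \ref{lem:tight} and \ref{lem:S}, we can choose $\delta$ and $R$, independently of $E$, so that $A\eps(R)\le1$ and $A^9\,\PP(\cT\text{ is not balanced})\le1$. By Lemma \ref{lem:S}, we can then choose $E_-$ so that $\|(1+2E_-/S)^q\|_9\le2$. H\"older's inequality gives $\|\Phi\|_3\le4\|1+1/S\|_9\le C$, where $C$ does not depend on $A$ or $q$.

Integrate first over $\cT_0$, and then over $(c_1,\cT_1),(c_2,\cT_2),\dots$ in this order. By \eqref{eq:path}, when its turn comes the pair $(c_i,\cT_i)$ with $i<k$ appears only in $\Phi(\cT_i)\Psi(g(c_i,V_i+w))$. Here $w=g_{v_{i+1}}$ is real and depends only on later variables. By H\"older's inequality and \eqref{eq:moment},
\[
\int\EE\big[\Phi(\cT)\Psi(g(c,h+w))\big]\,dm(c)\le\|\Phi\|_3\big(\eps(1)+A\eps(R)\big)\le C(\eps(1)+1).
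\]
The last pair is treated in the same way, without the factor $\Phi$. The lemma follows with $C_0=C(\eps(1)+1)$.
\end{proof}

\subsection{Conclusion}
Apply Lemma \ref{lem:exp} with $A=(4C_0)^2$. This fixes $\delta$, $R$ and $\omega$. Then take $q=4\omega^{-1}\log(4C_0)$, which fixes $E_-$. Let $|E|<E_-$. By Markov's inequality, each of the events
\[
\{\text{at least }k/2\text{ indices are not good}\},\qquad\Big\{\sum_{i<k}\ell_i\ge\omega k/4\Big\}
\]
has $\QQ_k$-probability at most $4^{-k}$. For $k\ge2$, Lemma \ref{lem:density} shows that, with $\QQ_k$-probability at least $3/8$, neither event occurs and $|h|\ge a_0$.

In that case let $l$ be the last good index. Then $|h_{v_l}|\le4R$, and by \eqref{eq:gain},
\[
\prod_{i<l}\frac{S_{v_i}}{|h_{v_i}|}\ge e^{\omega(k/4-1)} .
\]
Also $1/|h|\le CF_0(h)$ when $|h|\ge a_0$. Sum over the possible values of $l$, and use \eqref{eq:flow}, \eqref{eq:psiK} and \eqref{eq:XiK}. This gives
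\begin{align*}
\frac38e^{\omega(k/4-1)}&\le CR\sum_{l<k}\EE\Big[F_0(h)\sum_{|x|=l}|\psi(x)|\one_{\{|h_x|\le4R\}}\Big]\\
&\le CR^2\sum_{l<k}\langle F_0,(KP)^lF_0\rangle=C\pi R^2\sum_{l<k}\Xi(\gamma^{*l}).
\end{align*}
In the second line we used $\rho_E\chi_{4R}\le CRF_0$. By Proposition \ref{prop:res}, the right side is $O(k)$. This is a contradiction for large $k$.

Hence $\cR\cap(-E_-,E_-)\subset\cA$, and Lemma \ref{lem:type}(i) completes the proof.\qed

\appendix

\section{Local convergence}

Under Condition \textbf{C1} the next lemma is proved in \cite{CO}. The exploration used below comes from \cite{BCC,Jung,CO}. The only change is in the treatment of the diagonal.

\begin{lemma}\label{lem:local}
Let $\{A_n\}$ be a L\'evy--Khintchine ensemble with characteristics $(0,b,m)$, where $m$ satisfies Condition \textbf{C2}. Then the spectral measure of $-L_n$ at $e_1$ converges in distribution to $\mu_\varnothing$, for the topology of weak convergence.
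\end{lemma}

\begin{proof}
Let $\xi_n$ be an off-diagonal entry of $A_n$. By \cite[Corollary 15.16]{Kal}, $n\PP(\xi_n\in\cdot)\to m$ away from the origin. Moreover, for $\delta>0$,
\begin{align*}
n\,\EE\,\xi_n^2\one_{\{|\xi_n|\le\delta\}}&\to\int_{|x|\le\delta}x^2\,dm,\\
n\,\EE\,\xi_n\one_{\{|\xi_n|\le\delta\}}&\to b+\int_{|x|\le\delta}\frac{x^3}{1+x^2}\,dm-\int_{|x|>\delta}\frac x{1+x^2}\,dm .
\end{align*}
Consider $n-O(1)$ independent copies of $\xi_n$. Those of modulus greater than $\delta$ converge to a Poisson process. For the others, the variance of the sum and the expected sum of squares tend to zero as $n\to\infty$ and then $\delta\downarrow0$. So the ranked sequence, as an element of $\ell^2$, and its sum converge jointly in distribution to $((c_j)_j,d_\varnothing)$.

Fix $B$, and give the index $1$ the label $\varnothing$. Process the labelled indices in breadth-first order, up to depth $B$. To process $i$, reveal the entries $A_{ij}$ with $j$ not yet processed. Then label as the children of $i$ the $B$ unlabelled indices with the largest $|A_{ij}|$, breaking ties at random. The entries revealed at each step are i.i.d.\ and independent of the past, so the previous paragraph applies to them.

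Suppose that $i$ and $j$ are labelled, that $i$ is processed before $j$, and that $j$ is not a child of $i$. Then $A_{ij}\to0$ in probability. Indeed, either $j$ already has a label when $i$ is processed, and $A_{ij}$ is one fresh entry; or $j$ is selected later by another row, uniformly among the unlabelled indices and independently of row $i$.

It follows that the diagonal entry of $-L_n$ with label $v$ converges to $d_v+c_v$, jointly with the conductances. Let $B\to\infty$ slowly, extend the labelling to an injection into $\NN^f$, and use Skorokhod's representation. Almost surely $-L_n\delta_v\to H\delta_v$ in $\ell^2$ for every $v$. By Lemma \ref{lem:sa} the finitely supported vectors form a core for $H$. So the convergence holds in the strong resolvent sense \cite[Theorem VIII.25]{RS}, and the lemma follows.
\end{proof}

\section{Additional lemmas}

\begin{lemma}[Boundary values and Kolmogorov's inequality; see \cite{CMR}]\label{lem:Kol}
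Let $s$ be the Stieltjes transform of a nonzero finite positive measure $\mu$ on $\RR$. For almost every $E$, the limit $s(E+i0)$ exists and is finite and nonzero, and $\pi^{-1}\Im s(E+i0)$ is the density of the absolutely continuous part of $\mu$. Moreover, $|\{E:|s(E+i0)|>a\}|\le C\mu(\RR)/a$ for an absolute constant $C$.
\end{lemma}

\begin{lemma}[Rank one perturbations \cite{SW}]\label{lem:rank}
Let $H_0$ be self-adjoint, let $\mu^c$ be the spectral measure of $H_0+c\langle\varphi,\cdot\rangle\varphi$ at $\varphi$, and let $s_0$ be the Stieltjes transform of $\mu^0$. For $c\ne0$, the singular part of $\mu^c$ is carried by $\{E:s_0(E+i0)=-1/c\}$. Its continuous part is carried by $\{E:\int(x-E)^{-2}d\mu^0(x)=\infty\}$. If $|B|=0$, then $\mu^c(B)=0$ for almost every $c$.
\end{lemma}

\begin{lemma}[Esseen's inequality; see {\cite[Chapter 1]{Pet}}]\label{lem:Esseen}
For every real random variable $Z$ and every $a>0$,
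\[
\PP(|Z|\le a)\le Ca\int_{|u|\le1/a}|\EE e^{iuZ}|\,du,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{lemma}[{\cite[Theorem 19.2]{Dei}} and {\cite[Chapter IV]{Kato}}]\label{lem:KR}
If a compact positive operator on a Banach lattice has spectral radius $r>0$, then $r$ is an eigenvalue with a nonnegative eigenvector. On compact operators, the spectral radius is continuous for the operator norm.
\end{lemma}

\end{document}
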